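\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathrm{H}^m}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\env}{\operatorname{env}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetrization for the complex Hessian operator]{Sharp symmetrization for the complex $m$-Hessian operator when $m$ divides the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m$ be a proper divisor of $n$. We prove that balls minimize the complex $m$-Hessian capacity among compact subsets of $\C^n$ of given volume. We deduce a P\'olya--Szeg\H{o} principle, a Talenti comparison theorem, and a sharp Faber--Krahn inequality for the first eigenvalue. No symmetry or convexity is assumed. The main new ingredient is a convexity property of the energy as a function of the operator.
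\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}
Among sets of given volume, the ball has the least Newtonian capacity \cite{PS51}. This theorem of Poincar\'e, Faber and Szeg\H{o} belongs with the Faber--Krahn inequality and Talenti's theorem \cite{Tal76}: each reduces an optimal estimate for the Laplacian to the radial case. The usual proofs fail for the complex $m$-Hessian operator with $m\geq2$. Reflections in real hyperplanes do not preserve this operator, and its energy involves the Levi forms of the level sets.

Chu--Liu--McCleerey \cite{CLM}, continuing work of Badiane--Zeriahi \cite{BZ23}, showed that the complex $m$-Hessian operator has a first eigenvalue $\lambda_1(\Omega,f)$ with a unique normalized eigenfunction. Their lower bound for $\lambda_1$ involves the diameter of $\Omega$ and $\|f\|_{L^{2n}}$, and they suggested that the correct quantity is $\|f\|_{L^n}$. When $m$ divides $n$, we find the optimal lower bound, as part of a general symmetrization theory.

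Let $1\leq m<n$. We put $k=n/m$, and write $\kappa_n=\pi^n/n!$ for the volume of the unit ball of $\C^n$. The Hessian measure of an $m$-subharmonic ($m$-sh) function is normalized so that, for smooth $u$,
\[
\Hm(u)=\binom nm^{-1}\sigma_m(\cH u)\,dV,\qquad \cH u:=(u_{a\bar b}).
\]
The energy is $E_m(u)=\frac1{m+1}\int(-u)\Hm(u)$. The capacities are
\begin{gather*}
\Capa(K,U)=\sup\Big\{\int_K\Hm(u)\ \Big|\ u\text{ is $m$-sh on }U,\ -1\leq u\leq0\Big\},\\
\Capa(K)=\lim_{R\to\infty}\Capa(K,B_R).
\end{gather*}
Throughout, $\Omega\subset\C^n$ is a bounded strongly $m$-pseudoconvex domain. We write $K^*$ for the closed ball about $0$ with the same \emph{volume} as $K$, and $\Omega^\sharp$ for the open ball about $0$ whose closure has the same \emph{capacity} as $\ov\Omega$.

\begin{theorem}\label{T1}
Suppose that $m$ divides $n$. Then every compact set $K\subset\C^n$ satisfies
\begin{equation}\label{isocap}
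\Capa(K)\geq\Capa(K^*)=(k-1)^m\kappa_n^{m/n}\,|K|^{1-m/n}.
\end{equation}
In particular $|\Omega|\leq|\Omega^\sharp|$. If $K\subset\Omega$, then also
\begin{equation}\label{relcap}
\Capa(K,\Omega)\geq\Capa(K^*,\Omega^\sharp).
\end{equation}
\end{theorem}

For $f\geq0$ on $\Omega$, let $f^*$ be the radially decreasing rearrangement, extended by zero to $\Omega^\sharp$. For $u\leq0$, put $u^*=-(-u)^*$. We denote the finite energy class by $\mathcal E^1_m$.

\begin{theorem}\label{T2}
Suppose that $m$ divides $n$. Let $u\in C^0(\ov\Omega)$ be $m$-sh in $\Omega$ and zero on $\partial\Omega$.
\begin{enumerate}
\item If $u\in\mathcal E^1_m(\Omega)$, there is a radial $v\in\mathcal E_m^1(\Omega^\sharp)$ with
\[
v\leq u^*\quad\text{and}\quad E_m(v)\leq E_m(u).
\]
\item If $\Hm(u)\leq f\,dV$ with $0\leq f\in L^\infty(\Omega)$, then $v\leq u^*$, where $v$ is the radial solution of
\[
\Hm(v)=f^*dV\ \text{ in }\Omega^\sharp,\qquad v=0\ \text{ on }\partial\Omega^\sharp.
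\]
\end{enumerate}
\end{theorem}

For $0<f\in C^\infty(\ov\Omega)$, \cite[Theorems 1.1 and 1.2]{CLM} show that
\begin{equation}\label{Ray}
\lambda_1(\Omega,f)^m=\inf_{0\neq u\in\mathcal E^1_m(\Omega)}\frac{\int_\Omega(-u)\Hm(u)}{\int_\Omega(-u)^{m+1}f^m\,dV},
\end{equation}
and that the infimum is attained by an eigenfunction in $C^{1,1}(\ov\Omega)$. For other bounded weights $f\geq0$ we take \eqref{Ray} as the definition.

\begin{theorem}\label{T3}
Suppose that $m$ divides $n$, and let $0<f\in C^\infty(\ov\Omega)$. Then
\[
\lambda_1(\Omega,f)\ \geq\ \lambda_1(\Omega^\sharp,f^*)\ \geq\ n^{-\frac1m}\Big(\frac{n-m}{m+1}\Big)^{\frac{m+1}m}\frac{\kappa_n^{1/n}}{\|f\|_{L^n(\Omega)}}.
\]
In particular, balls minimize $\lambda_1(\Omega,1)$ among domains of given capacity.
\end{theorem}

The first inequality is an equality when $\Omega$ is a ball and $f$ is radially decreasing. The theorems apply, for example, to the $m$-Hessian operator on $\C^{2m}$ for every $m$. We do not prove them when $m$ does not divide $n$.

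\subsection{Remarks on the Proofs}
We deform the operator while keeping the set fixed. The polynomial $\binom nm^{-1}\sigma_m(A)$ is the mean of all principal $m\times m$ minors of $A$. Split the coordinates into $m$ blocks of size $k$, and let $Q_m(A)$ be the mean of those minors which use one index from each block. Averaging $Q_m$ over permutations of the coordinates gives back $\binom nm^{-1}\sigma_m$.

This identity cannot be used directly, since an $m$-sh function need not be admissible for $Q_m$. However, the averaging can be done one transposition at a time. By a theorem of Borcea--Br\"and\'en--Liggett \cite{BBL09}, every polynomial met on the way is hyperbolic. We show that the least energy below an obstacle is concave along such segments of polynomials. This reduces \eqref{isocap} to an inequality for $Q_m$.

The operator $Q_m$ is affine in the Laplacian of each block. We remove the blocks one at a time, by differentiating the energy in the size of a background form and applying the Newtonian isocapacitary inequality in $\C^k$. What remains is a Brunn--Minkowski inequality in $\R^m$.

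Both steps take place on a large flat torus. There we replace envelopes by solutions of Berman's zero temperature equation \cite{Ber19}, for which the a priori estimates are immediate.

\subsection{Previous Works}
Symmetrization for real Hessian equations goes back to Tso \cite{Tso89} and Trudinger \cite{Tru97}, and relies on inequalities between quermassintegrals. For the complex Monge--Amp\`ere operator, Berman--Berndtsson \cite{BB14} proved a P\'olya--Szeg\H{o} principle for $S^1$-invariant functions on the ball. Deng--Wang--Zhou \cite{DWZ26} recently obtained volume--capacity and Moser--Trudinger inequalities with the critical exponent for that operator.

For $1<m<n$, Dinew--Ko\l odziej \cite{DK14} proved that $|K|\leq C\,\Capa(K,\Omega)^a$ for every $a<n/(n-m)$. Related Sobolev and isocapacitary inequalities are in \cite{AC20,WZ22}. Pang--Sun--Wang--Zhou \cite{PSWZ26} have proved B\l ocki's conjecture \cite{Bl05} that $m$-sh functions are locally in $L^p$ for $p<nm/(n-m)$. We know of no published result identifying the best constant in \eqref{isocap} for any $1<m<n$.

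Several of our tools come from elsewhere. Hyperbolicity of combinations of principal minors was studied by Blekherman--Kummer--Sanyal--Shu--Sun \cite{BKSSS23}. Proposition \ref{block} is modeled on Witt Nystr\"om's formula for the Monge--Amp\`ere energy as the integral of a Chebyshev transform \cite{WN14}. Deriving functional inequalities from capacities of level sets is Maz'ya's method \cite{Maz11}.

\subsection{Further Directions}
We expect \eqref{isocap} to hold for all $m<n$. The deduction of \eqref{relcap} and of Theorems \ref{T2} and \ref{T3} from it does not use divisibility. Our proof of \eqref{isocap} does: the blocks must have dimension $n/m$ for their Newtonian kernels to decay like the fundamental solution of $\Hm$. We also leave open the description of the equality cases.

\subsection{Outline}
Section \ref{S2} collects background material. Section \ref{S3} reduces the problem to the block operator, which is treated in Section \ref{S4}. We prove Theorem \ref{T1} in Section \ref{S5}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S6}.

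\section{Background Results}\label{S2}

From now on $k=n/m\geq2$ is an integer, and we set
\[
\alpha=1-\frac1k,\qquad c_0=(k-1)^m\kappa_n,\qquad c_1=(k-1)^m\kappa_n^{1/k}.
\]

\subsection{Potential theory}
Let $D$ be a bounded strongly $m$-pseudoconvex domain, for instance a ball. The following facts are standard; see \cite{Bl05,DK14,Lu15,SA12}.

\smallskip\noindent
(P1) For $u,v\in\mathcal E^1_m(D)$,
\[
\int_D(v-u)\Hm(v)\leq E_m(u)-E_m(v)\leq\int_D(v-u)\Hm(u).
\]
(P2) For $0\geq h\in C^0_c(D)$, let $\env h$ be the largest $m$-sh minorant of $h$. It is bounded, tends to $0$ at $\partial D$ and has finite mass, so it lies in $\mathcal E^1_m(D)$. Its Hessian measure is carried by $\{\env h=h<0\}$.

\smallskip\noindent
(P3) Let $u$ be a bounded $m$-sh function on a bounded open set $U$, tending to $0$ at $\partial U$. The comparison principle gives
\[
t^m\Capa(\{u<-t\},U)\leq\int_U\Hm(u)\qquad(t>0).
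\]
(P4) If compact sets $K_i\subset D$ decrease to $K$, then $\Capa(K_i,D)\to\Capa(K,D)$.

\smallskip\noindent
(P5) If $m$-sh functions $u_i$ decrease to a locally bounded function $u$, then $u_i\Hm(u_i)\to u\,\Hm(u)$ weakly.

\subsection{Radial functions}
The function $G=-|z|^{2-2k}$ is $m$-sh, with $\Hm(G)=c_0\delta_0$. On a ball $B_\varrho$ we use the variable
\[
\xi=|z|^{2-2k}-\varrho^{2-2k}.
\]
Let $\psi$ be continuous, bounded, concave and nondecreasing on $[0,\infty)$, with $\psi(0)=0$. Then $v=-\psi(\xi)$ is $m$-sh, and for almost every $a>0$,
\begin{equation}\label{radial}
\int_{\{\xi>a\}}\Hm(v)=c_0\psi'(a)^m,\qquad E_m(v)=\frac{c_0}{m+1}\int_0^\infty(\psi')^{m+1}d\xi.
\end{equation}
If the last integral is finite, then $v\in\mathcal E^1_m(B_\varrho)$. We also have
\[
\Capa(\{\xi\geq a\},B_\varrho)=c_0a^{-m},\qquad \Capa(\ov B_r)=c_0r^{2(n-m)}=c_1|B_r|^\alpha.
\]

\subsection{Stable polynomials}
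A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. For $1\leq j\leq m$, let $\cS_j$ be the set of stable polynomials
\[
p(x)=\sum_{S\subset\{1,\dots,jk\},\ |S|=j}c_S\prod_{a\in S}x_a,\qquad c_S\geq0,
\]
such that $\partial_ap(1,\dots,1)=1/k$ for every $a$. By Euler's identity, $p(1,\dots,1)=1$. Permutations act on $\cS_j$ by permuting the variables. We need two known theorems.

\smallskip\noindent
(S1) \cite[Theorem 4.20]{BBL09} If $p$ is stable and multiaffine with nonnegative coefficients, and $\varsigma$ is a transposition, then $(1-\theta)p+\theta\,\varsigma p$ is stable for $0\leq\theta\leq1$. We call this operation a \emph{partial symmetrization}. It preserves $\cS_j$.

\smallskip\noindent
(S2) \cite[Proposition 2.2]{LS81} If $p$ and $g$ are stable and $p$ is homogeneous, then $p(\partial)g$ is stable or zero.

\smallskip
The \emph{lift} of $p\in\cS_j$ is the polynomial $P(A)=\sum_Sc_S\det A_S$ on Hermitian $jk\times jk$ matrices, where $A_S$ is the principal submatrix indexed by $S$. Put
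\[
\Gamma_P=\{A\mid P(A+sI)>0\text{ for all }s\geq0\}.
\]
The hyperbolicity in the next lemma is contained in \cite{BKSSS23}; we include the short proof.

\begin{lemma}\label{hyp}
Let $P$ be the lift of $p\in\cS_j$.
\begin{enumerate}
\item $P$ is hyperbolic with respect to $I$. The set $\Gamma_P$ is an open convex cone containing the positive definite matrices, and $\log P$ is concave on it.
\item If $A\in\Gamma_P$, then $\tr A>0$ and the derivative $DP(A)$ is positive definite.
\item The condition $A\in\Gamma_P$ is open in the pair $(p,A)$, where $p\in\cS_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be Hermitian, and let $B>\delta I$ with $\delta>0$. Put $Z=A+\sqrt{-1}(B-\delta I)$. The polynomials $\det(Z+\operatorname{diag}x)$ and $\tilde p(x)=\sum_Sc_S\prod_{a\notin S}x_a$ are stable, and
\[
\tilde p(\partial)\det(Z+\operatorname{diag}x)=P(Z+\operatorname{diag}x).
\]
The right side has leading part $p$, so it is stable by (S2). Setting every $x_a=\sqrt{-1}\delta$ gives $P(A+\sqrt{-1}B)\neq0$. Thus $P$ is hyperbolic with respect to every $B>0$, and (1) follows from G\aa rding's theory \cite{Gar59}.

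For $A\in\Gamma_P$ we have $P(A+sI)=\prod(s+\nu_i)$ with all $\nu_i>0$. Continuity of the roots gives (3). Also $\tr A=k\,DP(I)[A]=k\sum\nu_i>0$.

Finally, let $0\neq\Theta\geq0$. Since $P$ is hyperbolic with respect to $A$, we can write $P(A+s\Theta)=P(A)\prod(1+s\mu_i)$ with $\mu_i\geq0$. If $DP(A)[\Theta]=0$, then all the $\mu_i$ vanish, and the whole line $A+\R\Theta$ lies in $\Gamma_P$. This contradicts the positivity of the trace.
\end{proof}

\subsection{The block polynomial}
Define $b_j\in\cS_j$ by
\[
b_j(x)=\prod_{i=1}^j\frac{x_{(i-1)k+1}+\dots+x_{ik}}k,
\]
and let $Q_j$ be its lift. We put $Q_0=1$. For a $jk\times jk$ matrix $A$, let $A'$ be obtained by deleting the last $k$ rows and columns. Let $\Pi$ be the projection onto the last $k$ coordinates. Each minor in $Q_j$ uses exactly one of these coordinates, so
\begin{equation}\label{affine}
Q_j(A+\tau\Pi)=Q_j(A)+\tau Q_{j-1}(A').
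\end{equation}

\begin{lemma}\label{slices}
If $A\in\Gamma_{Q_j}$, then $A'\in\Gamma_{Q_{j-1}}$, and each of the $j$ diagonal blocks of $A$ has positive trace.
\end{lemma}

\begin{proof}
For $s\geq0$ we have $Q_{j-1}(A'+sI)=DQ_j(A+sI)[\Pi]>0$. By symmetry, the same holds when any other block is deleted. Deleting all blocks but one leaves a matrix in $\Gamma_{Q_1}=\{\tr>0\}$.
\end{proof}

Let $P_*(A)=\binom nm^{-1}\sigma_m(A)$. It is the lift of $p_*(x)=\binom nm^{-1}\sigma_m(x)$, and a smooth function $u$ is $m$-sh exactly when $\cH u\in\ov{\Gamma}_{P_*}$.

\begin{lemma}\label{chain}
Finitely many partial symmetrizations take $b_m$ to $p_*$.
\end{lemma}

\begin{proof}
Let $e_N$ be the mean of all permutations of $\{1,\dots,N\}$, in the group algebra. Since $p_*=e_nb_m$, it suffices to factor $e_n$ into elements of the form $(1-\theta)+\theta\varsigma$. Such factorizations are well known; see \cite{AH18}. To obtain one, put
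\[
t_a=(1-\theta_a)+\theta_a\,(a\ N),\qquad \theta_a=\frac1{N-a+1}.
\]
The random permutation $t_{N-1}\cdots t_1$ sends $N$ to a uniformly distributed index. Hence $e_N=t_{N-1}\cdots t_1e_{N-1}$, and we conclude by induction on $N$.
\end{proof}

\section{Convexity in the Operator}\label{S3}

Fix $L>0$, and let $Y=\C^k/(4L\mathbb Z)^{2k}$. Let $P$ be the lift of some $p\in\cS_j$, and let $B>0$ be a constant Hermitian matrix. We call $u\in C^\infty(Y^j)$ \emph{$(P,B)$-admissible} if $B+\cH u\in\Gamma_P$ everywhere. Admissible functions form a convex set, which is open in the $C^2$ topology. Define
\[
J_{P,B}(u)=\int_0^1\!\!\int_{Y^j}u\,P(B+s\cH u)\,dV\,ds.
\]
This plays the role of $-E_m$. The matrix $DP(B+\cH u)$ is a combination of cofactor matrices, so it is divergence free. Integration by parts gives
\[
\frac d{dt}\Big|_{t=0}J_{P,B}(u+tw)=\int_{Y^j}w\,P(B+\cH u)\,dV.
\]
The second variation is $-\int DP(B+\cH u)[w_aw_{\bar b}]\,dV$. Hence $J_{P,B}$ is concave on admissible functions. Moreover,
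\begin{equation}\label{Jprop}
\begin{gathered}
J_{P,B}(u+c)=J_{P,B}(u)+c\,P(B)|Y|^j\quad\text{for }c\in\R,\\
J_{P,B}(u)\leq0\quad\text{if $u\leq0$ is admissible.}
\end{gathered}
\end{equation}

\subsection{An auxiliary equation}
Fix $\phi\in C^\infty(Y^j)$ and $\Lambda>0$, and set
\[
\cF(p,B)=\sup\Big\{J_{P,B}(u)-\frac1\Lambda\int_{Y^j}e^{\Lambda(u-\phi)}dV\ \Big|\ u\text{ is $(P,B)$-admissible}\Big\}.
\]
If $\phi$ is itself admissible, then
\begin{equation}\label{Flow}
\cF(p,B)\geq J_{P,B}(\phi)-|Y|^j/\Lambda.
\end{equation}

\begin{proposition}\label{solve}
The supremum is attained at the unique admissible solution of
\begin{equation}\label{aux}
P(B+\cH u)=e^{\Lambda(u-\phi)}.
\end{equation}
This solution varies smoothly along smooth paths of pairs $(p,B)$ with $p\in\cS_j$ and $B>0$. It satisfies
\begin{equation}\label{upper}
u\leq\phi+C_0/\Lambda,\qquad C_0=j\log\big(1+\|B\|+\sup\|\cH\phi\|\big).
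\end{equation}
\end{proposition}

\begin{proof}
We first estimate an admissible solution $u$. At a maximum of $u-\phi$ we have $B+\cH u\leq(\|B\|+\|\cH\phi\|)I$, which gives \eqref{upper}. At a minimum of $u$ we have $\cH u\geq0$, so $u\geq\min\phi+\Lambda^{-1}\log P(B)$.

Let $\mathcal L$ be the linearization of $\log P(B+\cH u)$, and let $e$ be a constant real unit vector. By concavity of $\log P$,
\[
\mathcal Lu_{ee}\geq\Lambda(u_{ee}-\phi_{ee}),
\]
so $u_{ee}\leq\max\phi_{ee}$. As $\tr(B+\cH u)>0$, the full real Hessian of $u$ is bounded.

Since $P(B+\cH u)$ is also bounded away from zero, $B+\cH u$ stays in a fixed compact subset of $\Gamma_P$. By Lemma \ref{hyp}, the equation is uniformly elliptic there. The Evans--Krylov theorem and Schauder theory \cite[Chapter 17]{GT01} now bound all derivatives of $u$.

The operator $\mathcal L-\Lambda$ is invertible. The continuity method therefore applies along the path of obstacles $s\phi-(1-s)\Lambda^{-1}\log P(B)$, starting from $u=0$. This proves existence. Uniqueness follows from the maximum principle. Smooth dependence follows from the implicit function theorem and Lemma \ref{hyp}(3). Finally, $u$ is a critical point of a concave functional, so it is a maximizer.
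\end{proof}

\subsection{Reduction to the block operator}

\begin{proposition}\label{convex}
If $p_\theta=(1-\theta)p_0+\theta p_1$ lies in $\cS_j$ for all $\theta\in[0,1]$, then $\cF(p_\theta,B)$ is a convex function of $\theta$.
\end{proposition}

\begin{proof}
The function is smooth by Proposition \ref{solve}. Fix $\theta_0\in(0,1)$, and let $u$ be the maximizer for $p_{\theta_0}$. By Lemma \ref{hyp}(3) and compactness, $u$ is $(P_\theta,B)$-admissible for $\theta$ near $\theta_0$. For these $\theta$,
\[
\cF(p_\theta,B)\geq J_{P_\theta,B}(u)-\frac1\Lambda\int e^{\Lambda(u-\phi)}dV,
\]
with equality at $\theta_0$. The right side is affine in $\theta$. So the second derivative of the left side at $\theta_0$ is nonnegative.
\end{proof}

\begin{theorem}\label{reduce}
Let $\e,\delta>0$, and let $\phi\in C^\infty(Y^m)$ be $(P_*,\e I)$-admissible. After a permutation of the $n$ coordinates, there is a $(Q_m,\e I)$-admissible function $u\leq\phi$ with
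\[
J_{P_*,\e I}(\phi)\leq J_{Q_m,\e I}(u)+\delta.
\]
\end{theorem}

\begin{proof}
Let $p'=(1-\theta)p+\theta\,\varsigma p$ be a partial symmetrization of $p\in\cS_m$. For each permutation $\pi$, the polynomial $\pi p'$ lies on the segment from $\pi p$ to $\pi\varsigma p$, and this segment is in $\cS_m$ by (S1). Proposition \ref{convex} gives
\[
\max_\pi\cF(\pi p',\e I)\leq\max_\pi\cF(\pi p,\e I).
\]
By Lemma \ref{chain}, $\cF(p_*,\e I)\leq\cF(\pi b_m,\e I)$ for some $\pi$. Permute the coordinates so that $\pi$ is the identity.

Let $w$ be the maximizer for $b_m$, and put $u=w-C_0/\Lambda\leq\phi$. By \eqref{Flow} and \eqref{Jprop},
\[
J_{P_*,\e I}(\phi)-\frac{|Y|^m}\Lambda\leq J_{Q_m,\e I}(w)=J_{Q_m,\e I}(u)+\frac{C_0\e^m|Y|^m}\Lambda.
\]
It suffices to have chosen $\Lambda$ large.
\end{proof}

\section{The Block Operator}\label{S4}

Let $Y_0\subset Y$ be the open ball of radius $L$ about $0$, and put $\gamma=\kappa_k^{-1/k}/(k-1)$. For $\psi\in C^0(Y)$ and $q>0$, define
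\[
S_q\psi=\inf_{t\in\R}\Big(t+\gamma q\,\big|\{\psi<t\}\cap Y_0\big|^{-\alpha}\Big),
\]
where $0^{-\alpha}=+\infty$. This number is finite and nondecreasing in $\psi$ and in $q$. It satisfies $S_q(\psi+c)=S_q\psi+c$, so $S_q$ is $1$-Lipschitz for the supremum norm.

Acting in the last variable, $S_q$ therefore maps $C^0(Y^j)$ to $C^0(Y^{j-1})$. For $\psi\in C^0(Y^j)$ and $q\in(0,\infty)^j$, we write $S_q\psi$ for the number $S_{q_1}\cdots S_{q_j}\psi$. It is monotone in each $q_i$, and hence Lebesgue measurable in $q$.

\subsection{One block}

\begin{lemma}\label{fiber}
Let $\psi\in C^\infty(Y)$ and $\tau>0$ satisfy $\tau+\frac1k\tr\cH\psi\geq0$. Put $q=\tau|Y|$. Then, with $C_k$ depending only on $k$,
\[
\frac1{|Y|}\int_Y\psi\,dV\leq S_q\psi+C_k\,qL^{2-2k}.
\]
\end{lemma}

\begin{proof}
The function $\nu=\tau+\frac1k\tr\cH\psi$ is nonnegative and has integral $q$. Let $g$ be the Green function of $-\frac1k\tr\cH$ on $Y$, with mean zero. Then
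\begin{equation}\label{green}
\frac1{|Y|}\int_Y\psi\,dV=\psi(y)+\int_Yg(x-y)\nu(x)\,dV(x).
\end{equation}
On $[-3L,3L]^{2k}$, the function $g$ differs from the Euclidean fundamental solution by a smooth function. By scaling,
\[
g(x-y)\leq\frac{|x-y|^{2-2k}}{(k-1)\kappa_k}+C_kL^{2-2k}\qquad\text{for }x\in[-2L,2L]^{2k},\ y\in Y_0.
\]

Let $F\subset\{\psi<t\}\cap Y_0$ be compact with $|F|>0$. Let $\mu$ be its Newtonian equilibrium probability measure in $\C^k$. The potential of $\mu$ is everywhere at most the energy of $\mu$. By the classical isocapacitary inequality \cite[Theorem 11.17]{LL01}, this energy is at most that of a ball of volume $|F|$. Thus
\[
\int|x-y|^{2-2k}d\mu(y)\leq(|F|/\kappa_k)^{-\alpha}\qquad\text{for all }x\in\C^k.
\]
Integrating \eqref{green} against $\mu$ bounds the mean of $\psi$ by $t+\gamma q|F|^{-\alpha}+C_kqL^{2-2k}$. Now let $F$ exhaust $\{\psi<t\}\cap Y_0$, and take the infimum over $t$.
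\end{proof}

\subsection{Induction on the number of blocks}

\begin{proposition}\label{block}
Let $M>0$, and put $\e=M/|Y|$ and $\eta=C_kML^{2-2k}$. If $u\leq0$ is $(Q_j,\e I)$-admissible on $Y^j$, then
\[
J_{Q_j,\e I}(u)\leq\int_{(0,M)^j}\min\{0,\,S_qu+j\eta\}\,dq.
\]
\end{proposition}

\begin{proof}
Write $J_j=J_{Q_j,\e I}$. When $j=0$, the space $Y^0$ is a point of measure one and $J_0(u)=u$, so the statement is trivial. Assume it for $j-1$.

For $0<\tau\leq\e$, let $B_\tau=\e(I-\Pi)+\tau\Pi$. Apply Proposition \ref{solve} to $(b_j,B_\tau)$ with obstacle $\phi=u$. Call the maximizer $u_\tau$ and the maximum $F(\tau)$. We may take the same $C_0$ in \eqref{upper} for all $\tau$. Below, $C$ denotes constants independent of $\tau$ and $\Lambda$. By \eqref{Flow}, \eqref{upper} and \eqref{Jprop},
\begin{equation}\label{ends}
F(\e)\geq J_j(u)-C/\Lambda,\qquad F(\tau)\leq C/\Lambda\quad\text{for all }\tau.
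\end{equation}

Since $u_\tau$ is a critical point, only the variation of $B_\tau$ contributes to $F'$. By \eqref{affine},
\[
F'(\tau)=\int_YJ_{j-1}\big(u_\tau(\cdot,y)\big)\,dV(y).
\]
Each slice $u_\tau(\cdot,y)$ is $(Q_{j-1},\e I)$-admissible by Lemma \ref{slices}. The same is then true of
\[
w_\tau=\frac1{|Y|}\int_Yu_\tau(\cdot,y)\,dV(y)-\frac{C_0}\Lambda.
\]
Concavity of $J_{j-1}$ gives $F'(\tau)\leq|Y|J_{j-1}(w_\tau)+C/\Lambda$.

We have $u_\tau-C_0/\Lambda\leq u\leq0$, so $w_\tau\leq0$. By Lemma \ref{slices}, $u_\tau$ satisfies the hypothesis of Lemma \ref{fiber} in its last variable. Hence
\[
w_\tau\leq S_{\tau|Y|}u+\eta\quad\text{on }Y^{j-1}.
\]
The induction hypothesis, applied to $w_\tau$, now yields
\[
F'(\tau)\leq|Y|\int_{(0,M)^{j-1}}\min\{0,\,S_{(q',\tau|Y|)}u+j\eta\}\,dq'+\frac C\Lambda.
\]
Integrate over $\tau\in(\tau_0,\e)$ and use \eqref{ends}. Then let $\tau_0\to0$ and $\Lambda\to\infty$.
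\end{proof}

\subsection{A volume estimate}

\begin{lemma}\label{volume}
Let $\psi\in C^0(Y^m)$. Suppose that $\psi<-1$ on an open subset $U$ of the ball $B_r\subset\C^n$, where $r\leq L$. If $\gamma M\geq(\kappa_kr^{2k})^\alpha$, then for $0<s<1$,
\[
\big|\{q\in(0,M)^m\mid S_q\psi<-s\}\big|\geq c_1(1-s)^m|U|^\alpha.
\]
\end{lemma}

\begin{proof}
Write $z=(z_1,\dots,z_m)$ with $z_i\in\C^k$. Starting from $U_m=U$, we define sets $U_j\subset(\C^k)^j\times(0,\infty)^{m-j}$ by descending induction. A point $(z_1,\dots,z_{j-1},x_j,\dots,x_m)$ belongs to $U_{j-1}$ when
\[
0<x_j<\big|\{z_j\mid(z_1,\dots,z_j,x_{j+1},\dots,x_m)\in U_j\}\big|.
\]
These sets are open, and they all have measure $|U|$ by Fubini's theorem. Every coordinate $x_i$ is less than $\kappa_kr^{2k}$. The definition of $S_{q_j}$ shows, again by descending induction, that on $U_j$
\[
(S_{q_{j+1}}\cdots S_{q_m}\psi)(z_1,\dots,z_j)<-1+\gamma\sum_{i>j}q_ix_i^{-\alpha}.
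\]

Let $\Sigma=\{y\in(0,\infty)^m\mid\sum y_i^{1/k}<1\}$. Substituting $y_i=|z_i|^{2k}$ in the volume of the unit ball gives $\kappa_k^m|\Sigma|=\kappa_n$. For $x\in U_0$ and $y\in\Sigma$, put
\[
q_i=\frac{1-s}\gamma\,x_i^\alpha y_i^{1-\alpha}.
\]
Then $q\in(0,M)^m$, and the case $j=0$ above gives $S_q\psi<-s$.

Apply the Pr\'ekopa--Leindler inequality \cite{Gar02} on $\R^m$ to the functions $e^{\sum t_i}1_{U_0}(e^t)$ and $e^{\sum t_i}1_\Sigma(e^t)$. It shows that the points $(x_i^\alpha y_i^{1-\alpha})_i$ fill a set of measure at least $|U_0|^\alpha|\Sigma|^{1-\alpha}$. Finally,
\[
\gamma^{-m}|\Sigma|^{1/k}=(k-1)^m\kappa_n^{1/k}=c_1.\qedhere
\]
\end{proof}

\section{The Isocapacitary Inequality}\label{S5}

\subsection{Entire functions}

\begin{proposition}\label{entire}
Let $v\leq0$ be a smooth $m$-sh function on $\C^n$ with $|D^iv|\leq C(1+|z|)^{2-2k-i}$ for $i=0,1,2$. Then for every $t>0$,
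\[
\int_{\C^n}(-v)\Hm(v)\geq c_1t^{m+1}\,|\{v<-t\}|^\alpha.
\]
\end{proposition}

\begin{proof}
By homogeneity we may take $t=1$. Choose $r$ with $U=\{v<-1\}\subset B_r$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$. For $L>2r+2$, regard $\phi=\zeta(z/L)v$ as a function on $Y^m$.

We have $\cH\phi=\zeta(z/L)\cH v+O(L^{-2k})$. So we can fix $M$, independent of $L$, such that $\phi$ is $(P_*,\e I)$-admissible for $\e=M/|Y|=M(4L)^{-2k}$. We also take $M$ large enough for Lemma \ref{volume}.

Apply Theorem \ref{reduce} to $\phi$. The resulting function $u$ is nonpositive, and $u<-1$ on a permuted copy of $U$. Proposition \ref{block} and Lemma \ref{volume} therefore apply to it. Letting $\delta\to0$, we obtain
\begin{equation}\label{torus}
-J_{P_*,\e I}(\phi)\geq c_1|U|^\alpha\int_{m\eta}^1(1-s)^m\,ds,\qquad\eta=C_kML^{2-2k},
\end{equation}
as soon as $m\eta<1$.

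Now expand $J_{P_*,\e I}(\phi)$ in powers of $\e$. For $0\leq i<m$, the term containing $\e^{m-i}$ is bounded by
\[
CL^{-2k(m-i)}\int_{B_L}(1+|z|)^{2-2k-2ki}\,dV\leq CL^{2-2k}.
\]
The remaining term is $\frac1{m+1}\int\phi\,P_*(\cH\phi)\,dV$. Its integrand is dominated by $C(1+|z|)^{2-2k-2n}$, so it tends to $-\frac1{m+1}\int(-v)\Hm(v)$. Let $L\to\infty$ in \eqref{torus}.
\end{proof}

\subsection{Energy of envelopes}

\begin{lemma}\label{envelopes}
Let $D$ be a bounded strongly $m$-pseudoconvex domain, and let $0\geq h\in C_c^0(D)$.
\begin{enumerate}
\item We have
\[
E_m(\env h)\geq\int_0^\infty\sup_{t>s}\,(t-s)^m\Capa(\{h<-t\},D)\,ds.
\]
\item Suppose that $h\geq-a$ on $D$, and that $h=-a$ on an open set $U\subset D$. Let $\chi\in C^0_c(U)$ with $0\leq\chi\leq1$. Then for $b>0$,
\[
E_m(\env(h-b\chi))\leq E_m(\env h)+\frac{b^{m+1}}{m+1}\Capa(\supp\chi,U).
\]
\end{enumerate}
\end{lemma}

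\begin{proof}
(1) Let $u_s=\env\min(h+s,0)$, and take $0\leq s'<s<t$. By (P2), $u_s-u_{s'}\geq s-s'$ almost everywhere for $\Hm(u_s)$. So (P1) and (P3) give
\begin{align*}
E_m(u_{s'})-E_m(u_s)&\geq(s-s')\int_D\Hm(u_s)\\
&\geq(s-s')(t-s)^m\Capa(\{h<-t\},D).
\end{align*}
Take the supremum over $t$, which is a monotone function of $s$, and sum over finer and finer partitions.

(2) Let $v_b=\env(h-b\chi)$. Then $-a-b\leq v_b\leq-a$ on $U$. For $0\leq b'<b$, (P1) and (P2) give
\[
E_m(v_b)-E_m(v_{b'})\leq(b-b')\int\chi\,\Hm(v_b)\leq(b-b')\,b^m\Capa(\supp\chi,U).
\]
Sum over partitions again.
\end{proof}

This gives an analogue of Gr\"otzsch's inequality for moduli of rings.

\begin{proposition}\label{grotzsch}
Let $K\subset V\subset U$, where $K$ is compact and nonempty, and $V$ and $U$ are bounded open sets. Then
\[
\Capa(K)^{-1/m}\geq\Capa(\ov U)^{-1/m}+\Capa(V,U)^{-1/m}.
\]
\end{proposition}

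\begin{proof}
We may assume that $\Capa(V,U)<\infty$. Work in $D=B_R\supset\ov U$, and put
\[
a=\Capa(\ov U,D)^{-1/m},\qquad b=\Capa(V,U)^{-1/m}.
\]
Take $\chi_1\in C^0_c(D)$ and $\chi_2\in C^0_c(V)$ with values in $[0,1]$, equal to $1$ on $\ov U$ and on $K$ respectively. Apply Lemma \ref{envelopes}(1) to $-a\chi_1-b\chi_2$, and bound the energy of its envelope by using Lemma \ref{envelopes}(2) twice. This gives
\[
(a+b)^{m+1}\Capa(K,D)\leq a^{m+1}\Capa(\supp\chi_1,D)+b^{m+1}\Capa(V,U).
\]
As $\supp\chi_1$ shrinks to $\ov U$, the right side tends to $a+b$ by (P4). Thus $\Capa(K,D)^{-1/m}\geq a+b$. Let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $c>\Capa(K)$. By (P4), there are $R_0$ and $\chi\in C^0_c(B_{R_0})$ with $0\leq\chi\leq1$, $\chi=1$ on $K$, and $\Capa(\supp\chi,B_{R_0})<c$. For $R>R_0$, let $u$ be the envelope of $-\chi$ in $B_R$. By Lemma \ref{envelopes}(2), $(m+1)E_m(u)\leq c$.

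Put $N=R_0^{2k-2}$ and $\delta=NR^{2-2k}$. Define
\[
v=\max(u-2\delta,NG)\ \text{ in }B_R,\qquad v=NG\ \text{ outside }B_R.
\]
Since $v=NG$ near $\partial B_R$, this is a bounded $m$-sh function on $\C^n$. Its total mass is $c_0N^m$, all of it in $B_R$. Also $v\leq-1$ on $K$.

The function $v+\delta$ lies in $\mathcal E^1_m(B_R)$, and $v+\delta\geq u-\delta$. So (P1) gives $E_m(v+\delta)\leq E_m(u)+\delta c_0N^m$. Hence
\begin{equation}\label{glued}
\int_{\C^n}(-v)\Hm(v)\leq c+(m+2)\,\delta c_0N^m.
\end{equation}

Let $v_i$ be standard mollifications decreasing to $v$. They satisfy the hypotheses of Proposition \ref{entire}, with uniform constants outside $B_{2R}$. By (P5) and this uniform decay, their energies converge to that of $v$. For $t<1$, the sets $\{v_i<-t\}$ increase to a set containing $K$. The left side of \eqref{glued} is therefore at least $c_1|K|^\alpha$. Letting $R\to\infty$ and $c\to\Capa(K)$ proves \eqref{isocap}.

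Applying \eqref{isocap} to $\ov\Omega$ gives $|\Omega|\leq|\Omega^\sharp|$. Now let $K\subset\Omega$ with $|K|>0$. Write $K^*=\ov B_r$ and $\Omega^\sharp=B_\varrho$, so that $r<\varrho$. Use Proposition \ref{grotzsch} with $U=\Omega$, and shrink $V$ to $K$. By (P4) and \eqref{isocap},
\begin{align*}
\Capa(K,\Omega)^{-1/m}&\leq\Capa(K)^{-1/m}-\Capa(\ov\Omega)^{-1/m}\\
&\leq c_0^{-1/m}(r^{2-2k}-\varrho^{2-2k})=\Capa(K^*,\Omega^\sharp)^{-1/m}.
\end{align*}
This is \eqref{relcap}.\qed

\section{Applications}\label{S6}

We use the variable $\xi$ on $\Omega^\sharp=B_\varrho$. In Theorem \ref{T2} we may assume that $T=\sup|u|>0$.

\subsection{The P\'olya--Szeg\H{o} principle}

\begin{proof}[Proof of Theorem \ref{T2}(1)]
For $0<t<T$, define $a(t)>0$ by $\{u^*<-t\}=\{\xi>a(t)\}$. Exhausting $\{u<-t\}$ by compact sets, we get from \eqref{relcap} that
\[
\Capa(\{u<-t\},\Omega)\geq c_0a(t)^{-m}.
\]
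Put $\beta(s)=\sup_{0<t<T}(t-s)_+/a(t)$, a nonincreasing function of $s>0$. Apply Lemma \ref{envelopes}(1) to $h=\min(u+\delta,0)$. Since $u\leq\env h$, (P1) gives $E_m(u)\geq E_m(\env h)$. Letting $\delta\to0$, we find
\begin{equation}\label{PS}
E_m(u)\geq c_0\int_0^\infty\beta(s)^m\,ds.
\end{equation}

Define $\psi(\xi)=\inf_{s>0}(s+\xi\beta(s))$. This function is concave and nondecreasing, with $\psi(0+)=0$ and $\psi\leq T$. It satisfies $\psi(a(t))\geq t$, so $v=-\psi(\xi)\leq u^*$. For $\ell>0$,
\begin{align*}
\int_0^\infty(\psi'-\ell)_+\,d\xi&=\sup_{\xi\geq0}\,(\psi(\xi)-\ell\xi)\\
&\leq\inf\{s\mid\beta(s)\leq\ell\}=|\{\beta>\ell\}|.
\end{align*}
Multiplying by $m\ell^{m-1}$ and integrating in $\ell$ gives
\[
\frac1{m+1}\int_0^\infty(\psi')^{m+1}d\xi\leq\int_0^\infty\beta^m\,ds.
\]
By \eqref{radial} and \eqref{PS}, $E_m(v)\leq E_m(u)$.
\end{proof}

\subsection{The comparison theorem}

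\begin{proof}[Proof of Theorem \ref{T2}(2)]
By \eqref{radial}, $v=-\psi(\xi)$, where $\psi$ is the $C^1$ function with
\[
\psi(0)=0,\qquad c_0\psi'(a)^m=\int_{\{\xi>a\}}f^*\,dV.
\]
For $0<t<T$, put $K_t=\{u\leq-t\}$ and
\[
\theta(t)=\big(c_0/\Capa(K_t)\big)^{1/m}-\varrho^{2-2k}.
\]
The function $\theta$ is finite, nonnegative and nondecreasing. By \eqref{isocap}, $|K_t|\leq|\{\xi\geq\theta(t)\}|$. Consequently
\[
\int_{K_t}\Hm(u)\leq\int_{K_t}f\,dV\leq c_0\psi'(\theta(t))^m.
\]

Let $t<t'<t''<T$. Apply Proposition \ref{grotzsch} to $K=K_{t''}$, $V=\{u<-t'\}$ and $U=\{u<-t\}$, noting that $\ov U\subset K_t$. By (P3), applied to $u+t$ on $U$,
\[
\theta(t'')-\theta(t)\geq\Big(\frac{c_0}{\Capa(V,U)}\Big)^{1/m}\geq\frac{t'-t}{\psi'(\theta(t))}.
\]
Let $t'\to t''$. It follows that the nondecreasing function $\psi\circ\theta$ has derivative at least $1$ almost everywhere, so $\psi(\theta(t))\geq t$. Therefore
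\[
|\{u\leq-t\}|\leq|\{\xi\geq\theta(t)\}|\leq|\{v\leq-t\}|
\]
for all $0<t<T$. This means that $v\leq u^*$.
\end{proof}

\subsection{The first eigenvalue}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $u$ be the eigenfunction of $(\Omega,f)$, and let $v$ be given by Theorem \ref{T2}(1). By the Hardy--Littlewood inequality,
\[
\int_\Omega(-u)^{m+1}f^m\,dV\leq\int_{\Omega^\sharp}(-v)^{m+1}(f^*)^m\,dV.
\]
Since $E_m(v)\leq E_m(u)$, formula \eqref{Ray} gives $\lambda_1(\Omega,f)\geq\lambda_1(\Omega^\sharp,f^*)$. When $f=1$ we have $f^*\leq1$, so $\lambda_1(\Omega,1)\geq\lambda_1(\Omega^\sharp,1)$.

For the second inequality, recall that every function in $\mathcal E^1_m(\Omega^\sharp)$ is a decreasing limit of continuous ones vanishing on the boundary, with convergence of energies \cite{Lu15}. By the argument just given, applied on $\Omega^\sharp$, it suffices to bound the quotient in \eqref{Ray} for $v=-\psi(\xi)$.

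Since $f^*$ is radially decreasing, $f^*\leq\kappa_n^{-1/n}\|f\|_{L^n}|z|^{-2}$. Hardy's inequality on the half-line and \eqref{radial} give
\begin{align*}
\int_{\Omega^\sharp}\frac{(-v)^{m+1}}{|z|^{2m}}\,dV&\leq\frac{n\kappa_n}{k-1}\int_0^\infty\Big(\frac\psi\xi\Big)^{m+1}d\xi\\
&\leq\frac{n\kappa_n}{k-1}\Big(\frac{m+1}m\Big)^{m+1}\int_0^\infty(\psi')^{m+1}d\xi\\
&=n\Big(\frac{m+1}{n-m}\Big)^{m+1}\int_{\Omega^\sharp}(-v)\Hm(v).
\end{align*}
Combining these two estimates proves the stated bound.
\end{proof}

\end{document}
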